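\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ade}{\mathbb A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\GG}{\mathbf{\Gamma}}
\newcommand{\EE}{\mathbf E}
\newcommand{\zz}{\mathfrak z}
\newcommand{\latt}[1]{\langle #1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Orth}{O}
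\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[A valence inequality for orthogonal modular forms]{A valence inequality and the minimal slope of orthogonal modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11F55, 11F50, 11F72}
\keywords{Orthogonal modular forms, vanishing order, slope, Jacobi forms, residual spectrum}

\begin{abstract}
We prove a valence inequality for the vanishing orders of modular forms on $\Orth(n,2)$ at the one-dimensional cusps. It holds for all congruence subgroups, and it describes the possible ratios of order to weight up to a factor $O(n)$. As a consequence, the minimal slope for the lattice $2U\oplus L$, with $L$ of rank $l$, equals $(2\pi e^{3/2}/l)^{l/4}(\det L)^{-1/2}$ up to a factor polynomial in $l$, uniformly in $L$. We also show that no bound on the vanishing order of Jacobi forms can reach this value.
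\end{abstract}

\maketitle

\section{Introduction}
A modular form on $\Orth(n,2)$ has a Fourier--Jacobi expansion at every one-dimensional cusp. The coefficients are Jacobi forms of lattice index, which generalize those of Eichler and Zagier \cite{EZ85}. Let $L$ be an even positive definite lattice of rank $l\geq 1$, and let $U$ be the hyperbolic plane. A non-zero modular form $F$ of weight $k>0$ on the discriminant kernel $\widetilde{\Orth}^+(2U\oplus L)$ can be written as
$$
F(\tau,\zz,\omega)=\sum_{m\geq \ord(F)}\phi_m(\tau,\zz)e^{2\pi im\omega},\qquad \phi_m\in J_{k,L,m},\quad \phi_{\ord(F)}\neq 0.
$$
Its slope is $k/\ord(F)$, and we write $\varrho_L$ for the infimum of the slopes of all such forms. Thus $1/\varrho_L$ is the least constant for which every form of weight $k$ is determined by its coefficients of index at most $k/\varrho_L$. For the role of slopes in the birational geometry of modular varieties, see \cite{Tai82,Ma21}.

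For Siegel modular forms, a positive lower bound on the slope goes back to Eichler \cite{Eic75}. For $L$ of rank one, such a bound follows from the estimates for Jacobi forms due to Aoki \cite{Aok22} and Aoki--Ibukiyama--Poor \cite{AIP24}. In 2025, Li and Wang \cite[Theorem 1.3]{LW25} treated arbitrary rank. By bounding the vanishing order of the leading coefficient $\phi_{\ord(F)}$ at infinity, they obtained
$$
\varrho_L\geq 3\cdot 2^{3-2^l}\prod_{j=1}^l d_j^{-2^{j-1}}\qquad\text{whenever}\quad \bigoplus_{j=1}^l A_1(d_j)\subset L,\quad d_1\leq\dots\leq d_l.
$$
This bound is doubly exponentially small in the rank. They also explained how to compute $\varrho_L$ for forty root lattices of rank at most eight. In this paper we find the true size of $\varrho_L$ for every lattice.

\begin{theorem}[see Section \ref{sec:slope}]\label{MTH1}
For every even positive definite lattice $L$ of rank $l\geq 1$,
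$$
\log\frac{1}{\varrho_L}=\frac{l}{4}\log\frac{l}{2\pi e^{3/2}}+\frac12\log\det L+O\big(\log(l+1)\big),
$$
where the implied constant is absolute.
\end{theorem}

We deduce this from a result that treats all cusps at once. Let $M$ be an even lattice of signature $(n,2)$, $n\geq 3$, which contains an isotropic plane, and let $\GG$ be a congruence subgroup of $\Orth^+(M)$. The one-dimensional cusps are the $\GG$-orbits in the set $\cI$ of rational isotropic planes. To each cusp $I$ we attach a number $w_I(\GG)>0$, namely the volume of a standard horoball at $I$ modulo its stabilizer, divided by the volume of the modular variety (Definition \ref{def:weight}). For a subgroup of $\SL_2(\ZZ)$, the analogous numbers turn the classical valence formula into the inequality $\sum_c w_c\ord_c(f)\leq k$. The following is its counterpart for $\Orth(n,2)$.

\begin{theorem}[see Section \ref{sec:covering}]\label{MTH2}
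There is an absolute constant $C$ such that, for all $M$ and $\GG$ as above, every non-zero modular form $F$ of weight $k>0$ on $\GG$ satisfies
$$
\sum_{I\in\GG\backslash\cI}w_I(\GG)\ord_I(F)^{n-1}\leq (Cnk)^{n-1}.
$$
\end{theorem}

Up to the factor $Cn$, there is no other constraint on the ratios $\ord_I(F)/k$.

\begin{theorem}[see Section \ref{sec:existence}]\label{MTH3}
If the numbers $b_I\geq 0$, $I\in\GG\backslash\cI$, satisfy $\sum_I w_I(\GG)b_I^{n-1}<1$, then there is a non-zero cusp form $F$ on $\GG$, of some weight $k>0$, with $\ord_I(F)\geq b_Ik$ for all $I$.
\end{theorem}

Theorem \ref{MTH3} is a dimension count of the kind used by Tai \cite{Tai82} for Siegel modular forms. The main work lies in Theorem \ref{MTH2}. We show that the horoballs determined by the orders of $F$, shrunk by a factor $O(n)$, miss half of the modular variety. This step rests on property (T). We then show that any family of horoballs whose total volume is $C^n$ times that of the variety covers most of it.

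For the covering statement we use a second moment. Such arguments usually require density estimates for the non-tempered spectrum (see, e.g., \cite{JK22}), and we would need these uniformly in the level and the dimension. We avoid them by observing that the relevant spectral parameters outside a narrow strip are half-integers, so that one test function can annihilate all of them, whatever their multiplicities. Half-integrality comes from Arthur's classification (Theorem \ref{th:transfer}), as in the work of Bergeron and Clozel \cite{BC13} on hyperbolic manifolds. Polynomials adapted to the spectrum are a familiar tool for bounding the diameter of a graph \cite{CFM94}.

The method has to differ from that of \cite{LW25}. We show in Proposition \ref{prop:Jacobi} that there are Jacobi forms of index $m$ and order at least $m$ at infinity with $k/m$ as small as $l^{-l/2}e^{O(l)}(\det L)^{-1/2}$. For large $l$ this is far below $\varrho_L$.

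Section \ref{sec:prelim} fixes the notation. Theorem \ref{MTH3} is proved in Section \ref{sec:existence}. The two steps towards Theorem \ref{MTH2} occupy Sections \ref{sec:growth} and \ref{sec:covering}. Section \ref{sec:slope} contains the proof of Theorem \ref{MTH1} and the comparison with Jacobi forms. Throughout, $C,C_1,C_2,\dots$ and $c_1,c_2,\dots$ are positive absolute constants.

\section{Orthogonal modular forms and horoballs}\label{sec:prelim}
Let $M$ be as above, and put $V=M\otimes\QQ$ and $l=n-2$. Let $\cD$ be a connected component of
$$
\{[\cZ]\in\mathbb P(V\otimes\CC):\ (\cZ,\cZ)=0,\ (\cZ,\bar\cZ)<0\}.
$$
Then $\cD=G/K$, where $G$ is the identity component of $\Orth(V\otimes\RR)$ and $K\cong\SO(n)\times\SO(2)$. The group $\Orth^+(M)$ consists of the isometries of $M$ preserving $\cD$. A \emph{congruence subgroup} of $\Orth^+(M)$ is one that contains
$$
\GG(N)=\{g\in\Orth(M)\cap G:\ g\equiv 1 \bmod N\}
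$$
for some $N$. We always take $N\geq3$, so that $\GG(N)$ is neat.

A modular form of weight $k$ on $\GG$ is a holomorphic function on the affine cone over $\cD$ which is homogeneous of degree $-k$ and $\GG$-invariant. Characters of finite order can be removed by taking powers, which does not affect our statements. The Petersson norm
$$
\|F\|=|F(\cZ)|\cdot|(\cZ,\bar\cZ)/4|^{k/2}
$$
is a function on $X=\GG\backslash\cD$. It is bounded if $F$ is a cusp form.

Let $I\in\cI$. Choose a basis $e_1,e_2$ of $I\cap M$ and vectors $f_1,f_2\in V$ with $(f_i,f_j)=0$ and $(e_i,f_j)=-\delta_{ij}$. The orthogonal complement $V_0$ of these four vectors is positive definite, and we denote its form by $\latt{\cdot,\cdot}$. After changing the signs of $e_2$ and $f_2$ if necessary, the points $Z=(\tau,\zz,\omega)$ of $\cD$ are represented by
$$
\cZ=f_1+\tau f_2+\zz+\omega e_2+\big(\tfrac12\latt{\zz,\zz}-\tau\omega\big)e_1,\qquad \zz\in V_0\otimes\CC,
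$$
subject to
$$
y:=\im\tau>0,\qquad H=H_I(Z):=\im\omega-\frac{\latt{\im\zz,\im\zz}}{2y}>0.
$$
In these coordinates $\|F\|=|F(\tau,\zz,\omega)|(yH)^{k/2}$.

The majorant $|x|_Z^2=(x,x)+4|(x,\cZ)|^2/|(\cZ,\bar\cZ)|$ is positive definite on $V\otimes\RR$ and satisfies $|(x,x')|\leq|x|_Z|x'|_Z$. On $I$ it is given by
\begin{equation}\label{eq:majorant}
|de_1+ce_2|_Z^2=\frac{|c\tau+d|^2}{yH}.
\end{equation}
Hence $1/H_I(Z)$ is the covolume of $I\cap M$ for the majorant. In particular, $H_I$ does not depend on our choices, and $H_{\gamma I}(\gamma Z)=H_I(Z)$ for $\gamma\in\Orth^+(M)$. We call the sets $\{H_I>h\}$ \emph{horoballs}.

The order $\ord_I(F)\in\QQ_{\geq0}$ is the least $m$ with $\phi_m\neq0$ in the expansion $F=\sum_m\phi_m(\tau,\zz)e^{2\pi im\omega}$. It is also independent of the choices, because the one-parameter group of real translations in $\omega$ depends only on $e_1\wedge e_2$.

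We equip $\cD$ with the K\"ahler form $\Omega=-\frac{i}{2\pi}\partial\bar\partial\log(yH)$, which is the Chern form of the bundle of modular forms of weight one. Write $\zz=\alpha+\beta\tau$ with $\alpha,\beta\in V_0\otimes\RR$. As a function of $(\im\tau,\im\zz,\im\omega)$, the potential $-\log(yH)$ has Hessian determinant $(yH)^{-n}$. The volume form is therefore
\begin{equation}\label{eq:measure}
\frac{\Omega^n}{n!}=\frac{1}{(4\pi)^n}\cdot\frac{d\re\tau\,dy}{y^2}\,d\alpha\,d\beta\,d\re\omega\,\frac{dH}{H^n}.
\end{equation}
We write $\EE f$ and $\Var f$ for the mean and variance of a function on $X$ with respect to the volume normalized to be a probability measure.

\begin{definition}\label{def:weight}
Let $\GG_I$ be the stabilizer of $I$ in $\GG$. We put
$$
w_I(\GG)=\frac{\vol\big(\GG_I\backslash\{H_I>1/4\pi\}\big)}{\vol(X)}.
$$
\end{definition}

By \eqref{eq:measure}, for every $h>0$ we have
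\begin{equation}\label{eq:horoball}
\vol\big(\GG_I\backslash\{H_I>h\}\big)=w_I(\GG)(4\pi h)^{1-n}\vol(X).
\end{equation}
Unfolding shows that $w_I(\GG)$ is the mean of the function $\#\{I'\in\GG I:H_{I'}(Z)>1/4\pi\}$. Hence, for a subgroup $\GG'$ of finite index,
\begin{equation}\label{eq:subgroup}
w_I(\GG)=\sum_{I'\in\GG'\backslash\GG I}w_{I'}(\GG').
\end{equation}

Suppose that $\GG=\GG(N)$. Then $\GG_I$ acts trivially on $I^\perp/I$, and it acts on $\tau$ through a torsion-free subgroup $\overline\GG_I$ of finite index in $\SL_2(\ZZ)$. Let $A_I$ be the area of $\overline\GG_I\backslash\HH$. The kernel of $\GG_I\to\overline\GG_I$ is a lattice in a Heisenberg group. Its centre translates $\omega$ by the multiples of some $p_I>0$, and the quotient by the centre translates $(\alpha,\beta)$ by a lattice $\Lambda_I$, of covolume $\delta_I$ say. From \eqref{eq:measure} we get
\begin{equation}\label{eq:weight}
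w_I(\GG)\vol(X)=\frac{A_I\delta_Ip_I}{4\pi(n-1)}.
\end{equation}

\section{Modular forms with large vanishing order}\label{sec:existence}
We first bound the number of conditions imposed by one Fourier--Jacobi coefficient. As in \cite{Aok22,LW25}, the tool is specialization at torsion points.

\begin{lemma}\label{lem:conditions}
Let $\GG=\GG(N)$, $I\in\cI$ and $m>0$. The coefficients $\phi_m$ at $I$ of the cusp forms of weight $k$ on $\GG$ form a space of dimension at most $m^l\delta_I(kA_I/4\pi+1)$.
\end{lemma}

\begin{proof}
Fix $\tau_0\in\HH$, and let $\phi\neq0$ be such a coefficient. Suppose that it vanishes to order exactly $j$ along $\tau=\tau_0$. Since $\phi e^{2\pi im\omega}$ is $\GG_I$-invariant, the same holds along $\tau=\gamma\tau_0$ for all $\gamma\in\overline\GG_I$.

For $\alpha,\beta\in V_0$ consider $f(\tau)=e^{\pi im\latt{\beta,\beta}\tau}\phi(\tau,\alpha+\beta\tau)$. It transforms with weight $k$ under a subgroup of some finite index $s$ in $\overline\GG_I$ (cf.\ \cite[Theorem 1.3]{EZ85}). The boundedness of the Petersson norm implies that $|f|y^{k/2}$ is bounded, so $f$ is a cusp form. By density we can choose $\alpha,\beta$ with $f\neq0$. The classical valence formula gives $sj\leq ksA_I/4\pi$, that is, $j\leq kA_I/4\pi$.

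The coefficient of $(\tau-\tau_0)^j$ in $\phi$ is a section of a line bundle on the torus
$$
(V_0\otimes\CC)/\{\alpha+\beta\tau_0:(\alpha,\beta)\in\Lambda_I\}.
$$
This bundle does not depend on $\phi$. Its Riemann form is $m(\latt{\alpha,\beta'}-\latt{\beta,\alpha'})$ up to sign, with Pfaffian $m^l\delta_I$. So each step of the filtration by $j$ has dimension at most $m^l\delta_I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MTH3}]
Assume first that $\GG=\GG(N)$. By Hirzebruch--Mumford proportionality (\cite[Corollary 3.5]{Mum77}, see also \cite[Proposition 1.2]{GHS07}), the cusp forms of weight $k$ form a space of dimension $(1+o(1))\vol(X)k^n$ as $k\to\infty$ through multiples of $n$. We require that $\phi_m=0$ at each cusp $I$ for all $m\in p_I^{-1}\ZZ$ with $0<m<b_Ik$. By Lemma \ref{lem:conditions} and \eqref{eq:weight}, the number of conditions is at most
$$
\sum_{I\in\GG\backslash\cI}\frac{p_I\delta_I(b_Ik)^{n-1}}{n-1}\cdot\frac{kA_I}{4\pi}+o(k^n)=\vol(X)k^n\sum_{I\in\GG\backslash\cI}w_I(\GG)b_I^{n-1}+o(k^n).
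$$
Hence there is a non-zero solution for large $k$.

In general, choose $\GG(N)\subset\GG$. By \eqref{eq:subgroup} the hypothesis also holds for $\GG(N)$. If $F$ is a solution for $\GG(N)$, then $\prod_{\gamma\in\GG(N)\backslash\GG}F\circ\gamma$ is a solution for $\GG$.
\end{proof}

\section{Growth of the Petersson norm}\label{sec:growth}
In this section and the next we take $\GG=\GG(N)$, so that $X$ is a complete manifold of finite volume. Let $d(\cdot,\cdot)$, $\nabla$ and $\Delta=\operatorname{div}\nabla$ be the distance, gradient and Laplacian of the metric $\Omega$.

The form $\Omega$ restricts to the form of the same name on every subdomain attached to a subspace of signature $(n',2)$. Any two tangent vectors at a point are tangent to such a subdomain with $n'\leq4$, so the sectional curvatures of $\cD$ are bounded independently of $n$. By the Bishop--Gromov inequality, the balls $B_r$ of radius $r$ in $\cD$ satisfy
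\begin{equation}\label{eq:balls}
\vol(B_r)\leq e^{c_1nr}\vol(B_1),\qquad r\geq1.
\end{equation}
By the definition of $\Omega$, a form $F$ of weight $k$ satisfies $\Delta\log\|F\|=-c_2nk$ away from its zeros.

\begin{lemma}\label{lem:Poincare}
Every bounded smooth function $f$ on $X$ satisfies $\Var f\leq \frac{c_3}{n}\EE|\nabla f|^2$.
\end{lemma}

\begin{proof}
We may assume that $\EE f=0$, and we regard $f$ as a $K$-fixed vector in the space $L^2_0(\GG\backslash G)$ of functions of mean zero. By the Howe--Moore theorem \cite{HM79}, this space has no non-zero vector fixed by the subgroup $G_0=\SO^+(3,2)$. The group $G_0$ has property (T) \cite{BHV08}. So there is an element $g$ in a fixed compact subset of $G_0$ with $\|f\|_2\leq C\|gf-f\|_2$.

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. Then $g\in\exp(Y)K$, where $Y\in\mathfrak p$ has length bounded by an absolute constant, and $\|gf-f\|_2\leq\|Yf\|_2$. The group $K$ acts irreducibly on the $2n$-dimensional real space $\mathfrak p$. Averaging over $K$ therefore gives $\|Yf\|_2^2=|Y|^2\,\EE|\nabla f|^2/2n$.
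\end{proof}

\begin{lemma}\label{lem:growth}
Let $F\neq0$ be a cusp form of weight $k$. There is a $\GG$-invariant set $\cD_F\subset\cD$, whose image in $X$ has probability at least $1/2$, such that $F$ does not vanish on $\cD_F$ and
$$
\log\|F\|(Z')-\log\|F\|(Z)\leq Cnk\big(1+d(Z,Z')\big)\qquad\text{for all } Z\in\cD_F,\ Z'\in\cD.
$$
\end{lemma}

\begin{proof}
Put $\varepsilon=\min\{1,(100c_2c_3)^{-1}\}$, $u=\|F\|^{\varepsilon/k}$ and $a=\EE u$.

We first show that $u$ is concentrated near $a$. For $\delta>0$ the function $u_\delta=(\|F\|^2+\delta)^{\varepsilon/2k}$ is smooth and bounded. Since $x\mapsto\log(e^x+\delta)$ is convex with derivative in $(0,1)$, we have $\Delta\log u_\delta\geq-\varepsilon c_2n$. Equivalently,
$$
u_\delta\Delta u_\delta\geq|\nabla u_\delta|^2-\varepsilon c_2nu_\delta^2.
$$
For a compactly supported Lipschitz function $\chi$, integration by parts gives
$$
\EE(\chi^2u_\delta\Delta u_\delta)=-\EE(\chi^2|\nabla u_\delta|^2)-2\EE(\chi u_\delta\nabla\chi\cdot\nabla u_\delta)\leq\EE(u_\delta^2|\nabla\chi|^2).
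$$
Let $\chi$ increase to $1$ with $\sup|\nabla\chi|\to0$. We obtain $\EE|\nabla u_\delta|^2\leq\varepsilon c_2n\,\EE u_\delta^2$. By Lemma \ref{lem:Poincare}, letting $\delta\to0$ gives $\Var u\leq\EE u^2/100$, that is, $\Var u\leq a^2/99$. Thus $u\geq a/2$ outside a set of probability at most $4/99$.

Next, put $A=c_1+1$ and define
$$
W(Z)=\frac{1}{\lambda}\int_\cD u(Z')e^{-And(Z,Z')}\,dZ',\qquad\lambda=\int_\cD e^{-And(Z,Z')}\,dZ'.
$$
By \eqref{eq:balls} we have $\lambda\leq2e^{c_1n}\vol(B_1)$. The function $W$ is $\GG$-invariant with $\EE W=a$, so $W\leq4a$ outside a set of probability at most $1/4$. Let $\cD_F=\{u\geq a/2,\ W\leq4a\}$. Its probability exceeds $1/2$, and $W\leq 8u$ on it.

Finally, consider the bounded circular realization of $\cD$ centred at $Z'$. There $\|F\|=|\tilde F|\,h^{k/2}$ with $\tilde F$ holomorphic. The function $h$ is invariant under the stabilizer of $Z'$ and equals $(1-|\zeta_1|^2)(1-|\zeta_2|^2)$ on a maximal bidisc. Hence $h$ is bounded below by an absolute constant on the ball $B_1(Z')$. This ball is stable under the circle action, and $|\tilde F|^{\varepsilon/k}$ is plurisubharmonic. For $Z\in\cD_F$ it follows that
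$$
u(Z')\leq\frac{C}{\vol(B_1)}\int_{B_1(Z')}u\leq\frac{C\lambda}{\vol(B_1)}e^{An(1+d(Z,Z'))}W(Z)\leq16Ce^{c_1n}e^{An(1+d(Z,Z'))}u(Z).
$$
Taking logarithms proves the lemma.
\end{proof}

\begin{proposition}\label{prop:miss}
Let $F\neq0$ be a modular form of weight $k>0$. With probability at least $1/2$, a point $Z$ satisfies
$$
\ord_I(F)H_I(Z)\leq C_1nk\qquad\text{for all } I\in\cI.
$$
\end{proposition}

\begin{proof}
We may assume that $F$ is a cusp form. Otherwise we replace it by $F^jF_0$, where $F_0\neq0$ is a cusp form of weight at most $jk$, and lose a factor of $2$.

Let $Z\in\cD_F$ and $I\in\cI$. Write $Z=(\tau,\zz,\omega)$ in the coordinates at $I$, and put $b=\ord_I(F)$ and $H=H_I(Z)$. For $s\in\RR$ let $Z_s=(\tau,\zz,\omega+(s-i)H/2)$, so that $H_I(Z_s)=H/2$. The function $\omega'\mapsto F(\tau,\zz,\omega')e^{-2\pi ib\omega'}$ is holomorphic and bounded on the half-plane $\im\omega'\geq\im\omega-H/2$. The logarithm of its modulus is thus at most the Poisson integral of its boundary values. In terms of Petersson norms, this says that
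$$
\pi bH\leq\frac k2\log2+\int_\RR\big(\log\|F\|(Z_s)-\log\|F\|(Z)\big)\frac{ds}{\pi(1+s^2)}.
$$
For fixed $(\tau,\zz)$, the form $\Omega$ restricts to an absolute multiple of the hyperbolic metric on the half-plane $H_I>0$. Hence $d(Z,Z_s)\leq C\log(2+|s|)$, and Lemma \ref{lem:growth} bounds the integral by an absolute multiple of $nk$.
\end{proof}

\section{Covering by horoballs and the valence inequality}\label{sec:covering}
We recall some spherical harmonic analysis on $\cD$. Fix $I$ and coordinates as in Section \ref{sec:prelim}. Let $P_0$ be the minimal parabolic subgroup of $\SO(V)$ which stabilizes the flag $\QQ e_1\subset I$. The functions $y$ and $H$ are invariant under its unipotent radical, and the Iwasawa coordinates $t=(t_1,t_2)$ are given by
$$
y=e^{t_1-t_2},\qquad H=e^{t_1+t_2}.
$$
The Weyl group acts on $t$ by signed permutations, and $\rho=(\frac n2,\frac n2-1)$.

By the spherical Paley--Wiener theorem \cite[Chapter IV, \S7]{Hel84}, every Weyl invariant function $\kappa\in C_c^\infty(\RR^2)$ is the Abel transform of a bi-$K$-invariant function in $C_c^\infty(G)$. Let $R_\kappa$ be the associated convolution operator. It commutes with $G$ and satisfies
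\begin{equation}\label{eq:Abel}
R_\kappa\big(e^{\rho\cdot t}g(t)\big)=e^{\rho\cdot t}(\kappa*g)(t).
\end{equation}
On a spherical vector with parameter $\nu\in\CC^2$ it acts by $\hat\kappa(\nu)=\int\kappa(t)e^{\nu\cdot t}dt$. The constants have parameter $\rho$.

For $\varphi\in C_c^\infty(\RR_{>0}^2)$ we form the pseudo-Eisenstein series
$$
E_\varphi(Z)=\sum_{\gamma\in(\GG\cap P_0)\backslash\GG}\varphi\big(y(\gamma Z),H(\gamma Z)\big)\in C_c^\infty(X).
$$
To locate its spectrum we need the following part of the endoscopic classification.

\begin{theorem}[\cite{Art13,CZ21,Ish23}]\label{th:transfer}
Let $V'$ be a non-degenerate quadratic space over $\QQ$ of dimension at least $3$, and let $\pi$ occur in the discrete automorphic spectrum of $\SO(V')$. Then there are self-dual cuspidal representations $\tau_j$ of general linear groups and numbers $s_j\in\frac12\ZZ$ such that, at almost all primes, the Satake parameter of $\pi$ in the standard representation equals that of the isobaric sum $\boxplus_j\tau_j|\cdot|^{s_j}$.
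\end{theorem}

For quasi-split groups this is contained in \cite[Theorem 1.5.2]{Art13}. For the other groups of odd dimension it is the decomposition into near equivalence classes in the main theorem of \cite{Ish23}. In even dimension it follows from \cite[Theorem 2.1]{CZ21} by restriction from $\Orth(V')$. These works rely on results left unproved in \cite{Art13}, which are the subject of \cite{AGIKMS24} and \cite{HD26}.

Define
$$
\Sigma=\big\{s\in\CC:|\re s|\leq\tfrac12\big\}\cup\big\{\pm\tfrac j2:\ j=2,\dots,n-1\big\}.
$$

\begin{lemma}\label{lem:spectrum}
Let $\psi$ be a finite sum of series $E_\varphi$, possibly attached to different flags. Then
$$
\|R_\kappa(\psi-\EE\psi)\|_2\leq\|\psi\|_2\cdot\sup_{\nu\in\Sigma^2}|\hat\kappa(\nu)|.
$$
\end{lemma}

\begin{proof}
We show that all spherical parameters in the spectral decomposition of $\psi-\EE\psi$ lie in $\Sigma^2$. The space $\GG\backslash G$ is a connected component of the adelic quotient of $\SO(V)$ at level $N$. Extended by zero, $\psi$ is an adelic pseudo-Eisenstein series for the minimal parabolic subgroup, whose Levi factor is $\GL_1\times\GL_1\times\SO(V_0)$.

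By Langlands' spectral decomposition \cite[Chapters V and VI]{MW95}, $\psi$ lies in a direct integral of representations unitarily induced from discrete automorphic representations $\pi$ of Levi subgroups. Here $\pi$ has unitary central character and cuspidal support
$$
\chi_1|\cdot|^{\nu_1}\otimes\chi_2|\cdot|^{\nu_2}\otimes\sigma,
$$
where $\chi_1,\chi_2$ have finite order and $\sigma$ is an automorphic representation of the anisotropic group $\SO(V_0)$. Only the induced representations with a $K$-fixed vector contribute, and the parameter of such a vector is $(\nu_1,\nu_2)$. There are four Levi subgroups to consider.

\smallskip
(1) For the minimal Levi subgroup we have $\re\nu_1=\re\nu_2=0$.

\smallskip
(2) For $\GL_2\times\SO(V_0)$, the first factor of $\pi$ is residual, hence a unitary character of the determinant. So $|\re\nu_1|=|\re\nu_2|=\frac12$.

\smallskip
(3) For $\GL_1\times\SO(V_1)$, with $V_1$ of signature $(n-1,1)$, we have $\re\nu_1=0$. Let $\pi_1$ be the second factor of $\pi$. At almost all primes the Satake parameters of $\sigma$ are those of an isobaric representation $\Pi$. This follows from Theorem \ref{th:transfer} if $l\geq3$ and from automorphic induction if $l=2$, while $\Pi$ is empty if $l=1$. The Satake parameters of $\pi_1$ are then those of
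$$
\chi_2|\cdot|^{\nu_2}\boxplus\chi_2^{-1}|\cdot|^{-\nu_2}\boxplus\Pi.
$$
By Jacquet--Shalika \cite[Theorem 4.4]{JS81}, almost all Satake parameters determine the cuspidal constituents of an isobaric sum. Theorem \ref{th:transfer} for $\pi_1$ therefore gives $\nu_2\in\frac12\ZZ$. Moreover, $\pi_1$ has an $\SO(n-1)$-fixed vector. This is a square-integrable Laplace eigenfunction on a quotient of hyperbolic $(n-1)$-space, so its eigenvalue $(\frac n2-1)^2-\nu_2^2$ is non-negative. Hence $\nu_2\in\Sigma$.

\smallskip
(4) For $\SO(V)$ itself, the same comparison gives $\nu_1,\nu_2\in\frac12\ZZ$. Suppose that $\nu\notin\Sigma^2$. After applying the Weyl group we have $\nu_1\geq\frac n2$ and $\nu_2\leq0$. Take $K$ to be the stabilizer of $(i,0,i)$, and let $|\cdot|$ be the majorant norm at this point. The spherical function is $\Phi_\nu(g)=\int_Ke^{(\nu-\rho)\cdot t(gx)}dx$, where $t(g)$ is defined by
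$$
e^{t_1(g)}=|ge_1|,\qquad e^{t_1(g)+t_2(g)}=|g(e_1\wedge e_2)|.
$$
For $s\geq1$ let $g_s$ multiply $e_1$ by $e^s$ and $f_1$ by $e^{-s}$, and fix their orthogonal complement. For $x$ in a fixed neighbourhood of $1$ in $K$ we have $|g_sxe_1|\geq e^s/2$ and $|g_sx(e_1\wedge e_2)|\leq e^s$. Thus $t_1(g_sx)\geq0$ and $t_2(g_sx)\leq\log2$, and the integrand is at least $2^{\nu_2-\rho_2}$ there. Since the integrand is positive everywhere, the matrix coefficient $\Phi_\nu(g_s)$ does not tend to zero. By the Howe--Moore theorem the spherical vector is $G$-invariant. It is then constant on $X$ and orthogonal to $\psi-\EE\psi$.
\end{proof}

We next construct a test function which vanishes at the isolated points of $\Sigma$.

\begin{lemma}\label{lem:test}
For every sufficiently large $T$ there is a real Weyl invariant function $\kappa\in C_c^\infty(\RR^2)$, supported in $|t_1|+|t_2|\leq T+3$, such that
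$$
\sup_{\nu\in\Sigma^2}|\hat\kappa(\nu)|\leq e^{T/2}\qquad\text{and}\qquad\hat\kappa(\rho)\geq C_2^{-n}e^{nT/2}.
$$
\end{lemma}

\begin{proof}
The even function
$$
P(s)=\Big(\frac{\sinh(s/n)}{s/n}\Big)^{2n}\prod_{j=2}^{n-1}\frac{s^2-j^2/4}{n^2}
$$
is the Laplace transform of a distribution supported in $[-2,2]$. For $|\re s|\leq\frac12$ the first factor has modulus at most $C^{2n}(1+|s|/n)^{-2n}$, and the product has modulus at most $(1+|s|/n)^{2(n-2)}$. Hence $|P(s)|\leq C^{2n}$ in this strip. At the remaining points of $\Sigma$ we have $P(s)=0$. On the other hand,
$$
P(n/2)\geq\prod_{j=2}^{n-1}\frac{(n-j)(n+j)}{4n^2}\geq\frac{(n-2)!}{(4n)^{n-2}}\geq(12e)^{-n}.
$$

Put $Q(s)=\cosh(Ts)P(s)$. Choose a smooth Weyl invariant probability density $\kappa_0$ supported in $|t_1|+|t_2|\leq1$. Then $|\hat\kappa_0|\leq e^{n/2}$ on $\Sigma^2$, and $\hat\kappa_0(\rho)\geq1$ by Jensen's inequality. The function
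$$
\big(Q(\nu_1)+Q(\nu_2)\big)\hat\kappa_0(\nu)
$$
is the transform of a real, smooth, Weyl invariant function with the required support. On $\Sigma^2$ it is bounded by $2C^{2n}e^{n/2}e^{T/2}$. Since $\rho_2\in\Sigma$, its value at $\rho$ is at least $\frac14(12e)^{-n}e^{nT/2}$ for large $T$. It remains to divide by $2C^{2n}e^{n/2}$.
\end{proof}

\begin{proposition}\label{prop:cover}
Let $\mathcal S\subset\cI$ be non-empty and $\GG$-invariant, and let $h_I>0$, $I\in\mathcal S$, be constant on $\GG$-orbits. Put
$$
v=\sum_{I\in\GG\backslash\mathcal S}w_I(\GG)(4\pi h_I)^{1-n}.
$$
Then the probability that $H_I(Z)\leq h_I$ for all $I\in\mathcal S$ is at most $C_3^n/v$.
\end{proposition}

\begin{proof}
We start from a function supported very high in the cusps and spread it out by $R_\kappa$. Fix representatives $I$ of the finitely many orbits, together with coordinates. For each of them choose a non-negative $\chi_I\in C_c^\infty(\RR_{>0})$ such that
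$$
\theta_I(\tau)=\sum_{\gamma\in(\overline\GG_I)_\infty\backslash\overline\GG_I}\chi_I(\im\gamma\tau)
$$
has mean $1$ and mean square at most $2$ on the curve $\overline\GG_I\backslash\HH$. To see that this is possible, take any $\chi_I$ giving mean $1$ and replace it by $\delta\chi_I(y/\delta)$. The mean is unchanged. As $\delta\to0$, the component of $\theta_I$ in the continuous spectrum has norm $O(\delta^{1/2})$, and the component at each of the finitely many poles $s\in(\frac12,1)$ of the Eisenstein series has norm $O(\delta^{1-s})$; see \cite[Chapter 7]{Iwa02}. So $\theta_I\to1$ in $L^2$.

Choose also $\eta\in C_c^\infty(1,2)$ with $0\leq\eta\leq1$ and $(n-1)\int\eta(H)H^{-n}dH\geq\frac12$. Let $T$ be large, put $R=e^{T+4}$, and define
$$
\varphi_I(y,H)=\chi_I(y)\,\eta\Big(\frac{H}{Rh_I}\Big),\qquad\psi=\sum_{I\in\GG\backslash\mathcal S}E_{\varphi_I}.
$$
Summing first over $\GG_I$, we can write $\psi$ as a sum with one term for each plane in $\mathcal S$. The terms are the $\GG$-translates of the functions $\theta_I(\tau)\eta(H/Rh_I)$.

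For large $T$ these terms have disjoint supports. Indeed, each $\theta_I$ is compactly supported modulo $\overline\GG_I$. So if $Z$ lies in the support of the term of $I'$, then by \eqref{eq:majorant} the lattice $I'\cap M$ has a basis with $|x|_Z<1$, once $R$ is large enough. If this happens for two planes, the inner products between their basis vectors are integers of modulus less than $1$. The sum of the two planes is then isotropic, so they coincide.

From \eqref{eq:measure} and \eqref{eq:horoball} we now obtain
$$
\EE\psi\geq\tfrac12vR^{1-n}\qquad\text{and}\qquad\EE\psi^2\leq2\,\EE\psi.
$$
Let $\kappa$ be as in Lemma \ref{lem:test}, and put $f=R_\kappa\psi$. Then $\EE f=\hat\kappa(\rho)\EE\psi$, and Lemma \ref{lem:spectrum} gives
$$
\frac{\Var f}{(\EE f)^2}\leq\frac{e^T\cdot2\,\EE\psi}{C_2^{-2n}e^{nT}(\EE\psi)^2}\leq\frac{4C_2^{2n}e^{(1-n)T}R^{n-1}}{v}=\frac{4C_2^{2n}e^{4(n-1)}}{v}.
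$$
The parameter $T$ has cancelled, so it does not matter how large it had to be.

By \eqref{eq:Abel}, $f$ is a sum of series $E_{\varphi'_I}$, and on the support of $\varphi'_I$ we have
$$
\log H=t_1+t_2\geq\log(Rh_I)-T-3>\log h_I.
$$
Thus $f(Z)=0$ whenever $H_I(Z)\leq h_I$ for all $I\in\mathcal S$. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MTH2}]
By \eqref{eq:subgroup} we may assume that $\GG=\GG(N)$. Let $\mathcal S$ be the set of planes with $\ord_I(F)>0$, which we may suppose to be non-empty, and put $h_I=C_1nk/\ord_I(F)$. Propositions \ref{prop:miss} and \ref{prop:cover} give $1/2\leq C_3^n/v$. In other words,
$$
\sum_{I\in\GG\backslash\cI}w_I(\GG)\ord_I(F)^{n-1}\leq2C_3^n(4\pi C_1nk)^{n-1},
$$
and the right-hand side is at most $(Cnk)^{n-1}$ for a suitable $C$.
\end{proof}

\begin{remark}
Let $\GG'$ be a normal congruence subgroup of $\GG$, and suppose that the cusp $I$ splits into $s$ cusps of $\GG'$. Then $w_I(\GG')=w_I(\GG)/s$. By Theorems \ref{MTH2} and \ref{MTH3}, the supremum of $\ord_I(F)/k$ over the forms on $\GG'$ has exact order $s^{1/(n-1)}$ for fixed $\GG$. The usual passage to $\GG$ by taking norms gives only a bound linear in $s$.
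\end{remark}

\section{The minimal slope}\label{sec:slope}
From now on $M=2U\oplus L$ and $\GG=\widetilde\Orth^+(M)$, the subgroup acting trivially on $M'/M$. Let $I$ be the standard isotropic plane in $2U$, so that $\ord_I$ is the order used in the introduction. Theorems \ref{MTH2} and \ref{MTH3} give
\begin{equation}\label{eq:sandwich}
\frac{1}{Cn}\,w_I(\GG)^{\frac1{n-1}}\leq\varrho_L\leq w_I(\GG)^{\frac1{n-1}}.
\end{equation}
It remains to estimate $\vol(X)$ uniformly in $L$. An exact formula in terms of local densities is given in \cite{GHS07}. We control the local factors through a smooth group scheme, in the spirit of \cite{GY00}.

\begin{lemma}\label{lem:volume}
With an absolute implied constant,
$$
\vol(X)=e^{O(n)}(\det L)^{\frac{n+1}{2}}\prod_{j=2}^n\pi^{-j/2}\,\Gamma(j/2).
$$
\end{lemma}

\begin{proof}
Put $d=n+2$ and $D=d(d-1)/2$, and let $S$ be a Gram matrix of $M$. An isometry acts trivially on $M'/M$ exactly when it has the form $1+YS$ with $Y$ integral. Such a matrix is an isometry if and only if the quadratic form
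$$
q_Y(x)=x^tYx+\tfrac12(Yx)^tS(Yx)
$$
is zero. Since $M$ is even, this condition defines a scheme $\cG$ over $\ZZ$ by $d(d+1)/2$ equations in the entries of $Y$.

Put $Y\circ Y'=Y+Y'+YSY'$. Direct expansion gives
$$
q_{Y\circ Y'}(x)=q_{Y'}(x)+q_Y(x+SY'x).
$$
On $\cG$ we have $Y+Y^t+Y^tSY=0$, so $Y^t\circ Y=0$ and $1+SY$ is invertible. Hence $\cG$ is a group scheme under $\circ$. The differential of $Y\mapsto q_Y$ at $0$ is $Y\mapsto x^tYx$, which is surjective in every characteristic. By the displayed identity, the differential is surjective at every point of $\cG$. So $\cG$ is smooth over $\ZZ$, and its Lie algebra is the lattice $\wedge^2M$ of alternating matrices.

We use the Haar measures given by a generator of the invariant top forms on $\cG$. Let $U_p\subset\cG(\ZZ_p)$ be the subgroup of determinant one, which has index two. Then $\vol(U_p)=\frac12p^{-D}|\cG(\FF_p)|$. The spinor norms of $U_p$ include $\ZZ_p^\times$, so strong approximation gives $\SO(V)(\Ade)=\SO(V)(\QQ)\cdot G\cdot\prod_pU_p$. As the Tamagawa number of $\SO(V)$ is $2$ \cite{Wei82}, we get
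\begin{equation}\label{eq:Tamagawa}
\vol\big((\GG\cap G)\backslash G\big)\prod_p\vol(U_p)=2.
\end{equation}

For odd $p$, choose a basis in which $S\equiv\operatorname{diag}(S_1,0)\bmod p$, with $S_1$ invertible of size $r\geq4$. In block form, the equation $Y+Y^t+Y^tSY=0$ says that $1+Y_{11}S_1\in\Orth(S_1)$. It leaves $Y_{12}$ and the alternating part of $Y_{22}$ free and determines the other entries. Therefore
$$
\vol(U_p)=p^{-r(r-1)/2}\,|\SO(S_1)(\FF_p)|.
$$
This equals $\prod_{1\leq i<r/2}(1-p^{-2i})$, with an extra factor $1\pm p^{-r/2}$ if $r$ is even. Since $r\geq 4$, the product over all odd $p$ lies between two positive absolute constants.

For $p=2$, the graph of $Y\in\cG(\FF_2)$ is a maximal totally singular subspace for the non-degenerate quadratic form $x^tx'+\frac12(x')^tSx'$ in $2d$ variables. So $|\cG(\FF_2)|\leq\prod_{i=0}^{d-1}(2^i+1)\leq5\cdot2^D$. The homomorphism $Y\mapsto1+YS$ has unipotent kernel, so the smooth group $\cG_{\FF_2}$ has reductive rank at most $d$. The order formula for connected groups over finite fields \cite[\S11]{Ste68} then gives $|\cG(\FF_2)|\geq2^{D-d}$. Altogether $\prod_p\vol(U_p)=e^{O(n)}$.

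Finally, let $\epsilon_i$ be an orthogonal basis of $V\otimes\RR$ with $(\epsilon_i,\epsilon_i)=\pm1$, and declare the $\epsilon_i\wedge\epsilon_j$ orthonormal. The resulting Haar measure on $G$ is $(\det L)^{(d-1)/2}$ times the one in \eqref{eq:Tamagawa}, and $K$ has volume $2\pi\prod_{j=2}^n2\pi^{j/2}/\Gamma(j/2)$. The quotient metric on $\cD$ differs from $\Omega$ by a factor independent of $n$, so the two volume forms differ by $e^{O(n)}$. The passage from $\GG\cap G$ to $\GG$ and the centre $\{\pm1\}$ contribute bounded factors. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MTH1}]
The kernel of $\GG_I\to\Orth(L)$ is the integral Jacobi group. It acts on $\tau$ through $\SL_2(\ZZ)$, translates $(\alpha,\beta)$ by $L\oplus L$ and $\omega$ by $\ZZ$, and contains $\zz\mapsto-\zz$. By \eqref{eq:measure},
$$
w_I(\GG)\vol(X)=\frac{\det L}{24(n-1)s}\qquad\text{for some } 1\leq s\leq|\Orth(L)|.
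$$
Minkowski's bound $|\Orth(L)|\leq(2l)!$ shows that $\log s=O(n\log n)$. Stirling's formula gives
$$
\sum_{j=2}^n\log\big(\pi^{-j/2}\Gamma(j/2)\big)=\sum_{j=2}^n\frac j2\log\frac{j}{2\pi e}+O(n\log n)=\frac{n^2}{4}\log\frac{n}{2\pi e^{3/2}}+O(n\log n).
$$
Together with Lemma \ref{lem:volume}, this yields
$$
-\log w_I(\GG)=\frac{n-1}{2}\log\det L+\frac{n^2}{4}\log\frac{n}{2\pi e^{3/2}}+O(n\log n).
$$
We divide by $n-1=l+1$ and apply \eqref{eq:sandwich}.
\end{proof}

We close by comparing this with Jacobi forms. Following \cite{LW25}, let $J_{k,L,m}[q^m]$ be the space of holomorphic Jacobi forms $\sum f(a,\ell)q^a\zeta^\ell$ of weight $k$ and index $m$ for $L$ with $f(a,\ell)=0$ for $a<m$. The leading Fourier--Jacobi coefficient of a form of order $m$ is an $\widetilde\Orth(L)$-invariant element of this space.

\begin{proposition}\label{prop:Jacobi}
Let $\varrho$ be a rational number with
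$$
\varrho>\frac{12(2\pi)^{l/2}}{\Gamma(l/2+2)\sqrt{\det L}}.
$$
Then $J_{k,L,m}[q^m]$ contains a non-zero $\widetilde\Orth(L)$-invariant form for some $k,m$ with $k/m=\varrho$.
\end{proposition}

\begin{proof}
Let $m\to\infty$ with $k=\varrho m$ an even integer. The theta decomposition identifies $J_{k,L,m}$ with a space of vector-valued modular forms of weight $k-l/2$ whose rank is $r=\frac12m^l\det L+O_L(1)$. By the Riemann--Roch formula \cite[\S7]{Bor00}, its dimension is
$$
\frac{rk}{12}+O_L(r)=\frac{\varrho\det L}{24}\,m^{l+1}+o(m^{l+1}).
$$
Since $f(a,\ell)=f(a,-\ell)$, the conditions defining $J_{k,L,m}[q^m]$ are indexed by the pairs $(a,\pm\ell)$ with $0\leq a<m$, $\ell\in L'$ and $\latt{\ell,\ell}\leq2am$. Their number is
$$
\frac{(2\pi)^{l/2}\sqrt{\det L}}{2\,\Gamma(l/2+2)}\,m^{l+1}+o(m^{l+1}).
$$
So the space is non-zero for large $m$. The product of the $\widetilde\Orth(L)$-translates of a non-zero element is invariant, and its weight, index and order are all multiplied by $|\widetilde\Orth(L)|$.
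\end{proof}

\begin{remark}
By Theorem \ref{MTH1} and Proposition \ref{prop:Jacobi}, there is an absolute constant $l_0$ with the following property. For every $L$ of rank at least $l_0$, some invariant form in a space $J_{k,L,m}[q^m]$ is not the leading coefficient of any modular form on $\GG$, and neither is any of its powers. This contrasts with the forty root lattices discussed in \cite[Section 5]{LW25}, for which every such form occurs.
\end{remark}

\begin{remark}
In \cite[Section 5]{LW25} the infimum defining $\varrho_L$ is taken over symmetric formal Fourier--Jacobi series. Our upper bound on $\varrho_L$ applies to that quantity as well, but our proof of the lower bound uses convergence. The two definitions agree if these formal series are modular, as conjectured there. Pollack \cite{Pol26} has proved automatic convergence in an adelic formulation.
\end{remark}

\begin{remark}
We do not know whether the factor $n$ in Theorem \ref{MTH2} and in \eqref{eq:sandwich} can be removed. It enters only through Lemma \ref{lem:growth}.
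\end{remark}

\end{document}
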